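\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
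\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\LD}{LD}
\DeclareMathOperator{\HD}{HD}

\begin{document}

\title[Carleson measure estimates and parabolic uniform rectifiability]{Carleson measure estimates characterize parabolic uniform rectifiability for Dahlberg--Kenig--Pipher operators, without capacity conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\ree$ be an open set with interior corkscrews and parabolic Ahlfors--David regular boundary. Let $L=\partial_t-\dv A\nabla$ have real, possibly non-symmetric, coefficients satisfying the Dahlberg--Kenig--Pipher condition. We prove that the following are equivalent:
\begin{itemize}
\item[(i)] Bounded solutions of $Lv=0$ satisfy Carleson measure estimates.
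\item[(ii)] The parabolic measure of $L$ admits a corona decomposition.
\item[(iii)] $\partial\Omega$ is parabolic uniformly rectifiable.
\end{itemize}
Bortz, Hidalgo-Palencia, Hofmann and Warta obtained this equivalence for the heat equation under a time-symmetric capacity density condition. We need no hypothesis of that kind. For this class of coefficients, the implication from (i) to (iii) was open even in Lip(1,1/2) graph domains. Its proof is an induction on the flux of the Green function through its level sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The amount by which bounded solutions of a diffusion equation can oscillate near the boundary of a domain reflects the shape of that boundary. For harmonic functions in a corkscrew domain with Ahlfors--David regular boundary, a Carleson measure estimate on the gradient holds exactly when the boundary is uniformly rectifiable \cite{HMM,GMT}. Bortz, Hidalgo-Palencia, Hofmann and Warta \cite{BHHW} recently proved a version of this for the heat equation.

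Their theorem has a hypothesis that the elliptic one does not. The complement of the domain must have ample thermal capacity in both the past and the future of every boundary point, at every scale (the time-symmetric capacity density condition, TSCDC). This excludes all bounded domains, and the complement of a set as simple as $\{x_1=0,\ t\ge0\}$. They also expect a version for variable coefficients. In this paper we remove the TSCDC, and we prove the characterization for all operators in the Dahlberg--Kenig--Pipher class.

\subsection{Main result}

Throughout, $\Sigma=\partial\Omega$, $\delta$ is the parabolic distance to $\Sigma$, and $B(X,r)$ is a parabolic ball. The remaining terminology is explained in Section~\ref{sec:prelim}.

\begin{definition}[DKP operators]\label{def:DKP}
We call $L=\partial_t-\dv A\nabla$ a \emph{DKP operator} in $\Omega$ if $A$ is a real, locally Lipschitz $n\times n$ matrix function and, for some constant $C_A$,
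\[
A\xi\cdot\xi\ge C_A^{-1}|\xi|^2,\qquad |A|+\delta|\nabla A|+\delta^2|\partial_tA|\le C_A,
\]
\[
\int_{\Omega\cap B(Y,r)}\big(\delta|\nabla A|^2+\delta^3|\partial_tA|^2\big)\le C_Ar^{n+1},\qquad Y\in\Sigma,\ r>0.
\]
\end{definition}

\begin{definition}[Carleson measure estimates, p-CME]
We say that \emph{p-CME holds for $L$} if every bounded weak solution of $Lv=0$ in $\Omega$ satisfies
\[
\int_{\Omega\cap B(Y,r)}|\nabla v|^2\delta\le C_{\rm CME}\|v\|_\infty^2\,r^{n+1},\qquad Y\in\Sigma,\ r>0.
\]
\end{definition}

\begin{theorem}[p-CME $\iff$ corona $\iff$ p-UR]\label{th:main}
Let $\Omega\subset\ree$ be an open set with interior corkscrews and parabolic Ahlfors--David regular (p-ADR) boundary $\Sigma$. Let $L$ be a DKP operator in $\Omega$. The following are quantitatively equivalent:
\begin{enumerate}
\item p-CME holds for $L$.
\item The parabolic measure of $L$ admits a corona decomposition (Definition~\ref{def:corona}).
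\item $\Sigma$ is parabolic uniformly rectifiable (p-UR).
\end{enumerate}
\end{theorem}

The complement of a p-ADR set always has interior corkscrews. So a p-ADR set is p-UR if and only if bounded caloric functions in its complement satisfy Carleson measure estimates, with no further assumption. For general $\Omega$ the corkscrew condition is needed already in the elliptic theory; see the discussion in \cite{BHHW}. It plays no role in the main step of the proof, which is the following.

\begin{theorem}[Corona decomposition implies p-UR]\label{th:main2}
Let $\Omega$ be an open set with p-ADR boundary $\Sigma$, and let $L$ be a DKP operator in $\Omega$. If the parabolic measure of $L$ admits a corona decomposition, then $\Sigma$ is p-UR.
\end{theorem}

We say that parabolic measure $\omega$ is \emph{weak-$A_\infty$} if there are $C,\vartheta>0$ such that
\[
\omega^X(E)\le C\big(\sigma(E)/r^{n+1}\big)^{\vartheta}\,\omega^X(B(Y,2r))
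\]
whenever $Y\in\Sigma$, $r<\diam\Sigma$, $E\subset\Sigma\cap B(Y,r)$ is Borel, and $X\in\Omega\setminus B(Y,4r)$.

\begin{corollary}[Weak-$A_\infty$ implies p-UR]\label{cor:Ainfty}
Let $\Omega$ and $L$ be as in Theorem~\ref{th:main}. If the parabolic measure of $L$ is weak-$A_\infty$, then $\Sigma$ is p-UR.
\end{corollary}

\subsection{Historical context}

Bortz, Hofmann, Martell and Nystr\"om proved Corollary~\ref{cor:Ainfty} for the heat equation, first for graphs \cite{BHMNg} and then for time-symmetrically ADR boundaries \cite{BHMN}. The proof in \cite{BHHW} relies on their construction of approximating graphs. Bortz, Ferris, Hidalgo-Palencia and Hofmann \cite{BFHH} treated variable coefficients in graph domains under a stronger $L^1$ Carleson condition, assuming in the non-symmetric case solvability for both $L$ and $L^*$. They ask whether the $L^2$ Carleson condition is enough. Corollary~\ref{cor:Ainfty} answers this for the coefficients of Definition~\ref{def:DKP}.

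In the elliptic setting, the DKP class goes back to Dahlberg and to Kenig and Pipher \cite{KP}. Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ} solved the free boundary problem for this class in uniform domains. The results that we know without connectivity \cite{AGMT,CHM} are based on the $L^1$ condition. A different route to p-UR, through the parabolic Riesz transform and a weak geometric lemma, has just been opened in \cite{Ho,HHM}; we do not use it.

We claim no novelty for (3)$\Rightarrow$(1). For the heat equation it is the main theorem of \cite{BHHLN}, and the corresponding estimate for DKP operators in graph domains goes back to \cite{HL05}. We include a short proof for completeness.

Several of our tools come from earlier work. The oscillating solutions and the randomization in Section~\ref{sec:corona} are due to Garnett, Mourgoglou and Tolsa \cite{GMT}, and Lemma~\ref{lem:osc} simplifies the parabolic construction of \cite{BHHW}. Freezing DKP coefficients by compactness is an idea of \cite{HMMTZ}. Lemma~\ref{lem:touch} is a form of Caffarelli's lemma on linear behavior at touching points \cite{Ca}. Section~\ref{sec:persist} linearizes in the manner of De Silva \cite{De}; the principle that a nearly maximal gradient forces flatness comes from Alt and Caffarelli \cite{AC}. The integrations by parts follow the tradition of \cite{KP}, and the logarithmic test function is Moser's \cite{Mo}.

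\subsection{Outline of the proof and the paper}

In Section~\ref{sec:corona} we build the corona decomposition, using only potentials of surface measure. It gives, on each tree, an adjoint Green function $u$ of linear growth. No boundary continuity is needed for this.

For constant coefficients one would now bound $\int u|\nabla^2u|^2$ by integrating by parts. For variable coefficients that computation leaves an error that is linear in $\nabla A$, which the DKP condition does not control. We work instead with the \emph{flux} $f=A\nabla u\cdot\nabla u/|\nabla u|$. It is conserved when $A$ varies across flat level sets, and for this reason its equation produces only quadratic errors.

Section~\ref{sec:flat} finds a point where $u$ is nearly affine. Suppose that no such point below it has noticeably larger flux. Section~\ref{sec:persist} shows that flatness then persists at smaller scales until the flux drops, and that the flux obeys a sharp upper bound meanwhile. Section~\ref{sec:stop} uses this one-sided bound to show that the flux rarely drops, and estimates the $\beta$-numbers directly. As the flux is bounded, it can increase noticeably only a bounded number of times. That induction, and the proofs of the main results, are in Section~\ref{sec:proof}.

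\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}

Points of $\ree=\R^n\times\R$ are written $X=(x,t)$, with $t=t(X)$. Distances and balls refer to $\|X\|=\max\{|x|,|t|^{1/2}\}$. A vector $\xi\in\R^n$ is identified with $(\xi,0)$, the gradient $\nabla$ is spatial, and $\partial_\xi=\xi\cdot\nabla$. Integrals with no measure displayed are Lebesgue integrals. A constant is \emph{structural} if it depends only on $n$ and the constants in the hypotheses. We take $n\ge2$, as in \cite{BHHLN}, but this matters only for the results quoted in the proof of (3)$\Rightarrow$(1).

\subsection{Geometric framework}

Let $\sigma$ be the $(n+1)$-dimensional parabolic Hausdorff measure on $\Sigma$. The set $\Sigma$ is \emph{p-ADR} if $\sigma(B(Y,r))\approx r^{n+1}$ for $Y\in\Sigma$ and $r<\diam\Sigma$. The set $\Omega$ has \emph{interior corkscrews} if each such $B(Y,r)\cap\Omega$ contains a ball of radius comparable to $r$.

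The part of $B(Y,r)$ in a time slab of thickness $(ar)^2$ is covered by $Ca^{-n}$ balls of radius $ar$, so its $\sigma$-measure is at most $Car^{n+1}$. Hence, for a structural $a\in(0,1)$,
\begin{equation}\label{eq:twopoints}
\text{$\Sigma\cap B(Y,r)$ contains two points whose times differ by at least $(ar)^2$.}
\end{equation}
This is the only information about the time direction that we need.

Let $\D$ be a system of dyadic cubes on $\Sigma$ \cite{Ch}, and $\D(Q)$ the descendants of $Q$, including $Q$. A cube has a size $\ell(Q)\in2^{\mathbb Z}$ and a center $Z_Q$, and
\[
\Sigma\cap B(Z_Q,c_0\ell(Q))\subset Q,\qquad \{\dist(\cdot,Q)\le\ell(Q)\}\subset B_Q:=B(Z_Q,C\ell(Q)).
\]
We only use cubes with $\ell(Q)\lesssim\diam\Sigma$. Put
\[
\beta(Q)^2=\inf_\Pi\fint_{\Sigma\cap B_Q}\Big(\frac{\dist(Y,\Pi)}{\ell(Q)}\Big)^2d\sigma(Y),
\]
where $\Pi$ ranges over hyperplanes parallel to the time axis. The p-ADR set $\Sigma$ is \emph{p-UR} if $\sum_{Q\in\D(Q^0)}\beta(Q)^2\sigma(Q)\lesssim\sigma(Q^0)$ for all $Q^0\in\D$. This is the dyadic form of the usual definition.

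A \emph{tree} is a family $\bS\subset\D$ with a largest cube $Q(\bS)$ that contains every cube lying between one of its members and $Q(\bS)$. The function $d_\bS(X)=\inf_{Q\in\bS}(\dist(X,Q)+\ell(Q))$ is $1$-Lipschitz.

\begin{lemma}[Two packing criteria]\label{lem:pack}
\emph{(a)} Let $\bS$ be a tree and $K\ge1$. Consider the cubes $Q$ with $\ell(Q)\le K\ell(Q(\bS))$ such that $K^{-1}\ell(Q)\le d_\bS(Y)\le K\ell(Q)$ for some $Y\in\Sigma\cap B(Z_Q,K\ell(Q))$. The sum of their measures is at most $C_K\sigma(Q(\bS))$.

\emph{(b)} Let $0\le b_Q\le C$. Suppose that in each cube $Q$ the function $\sum_{Q'\in\D(Q)}b_{Q'}1_{Q'}$ is at most $N$ on a set of measure at least $c\,\sigma(Q)$. Then $\sum_{Q'\in\D(Q)}b_{Q'}\sigma(Q')\lesssim\sigma(Q)$ for all $Q$.
\end{lemma}

\begin{proof}
In (a), $d_\bS\approx_K\ell(Q)$ on $B(Y,\ell(Q)/2K)$. These balls therefore have bounded overlap, and they lie in a fixed dilate of $B_{Q(\bS)}$. Part (b) is the John--Nirenberg--Str\"omberg lemma \cite[Part IV, Lemma 1.12]{DS}.
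\end{proof}

\subsection{PDE framework}

Extend $A$ by the identity outside $\Omega$. We use freely the Caccioppoli and Harnack inequalities \cite{Mo}, and Aronson's two-sided Gaussian bounds \cite{Ar} for the fundamental solution $\Gamma(X,Y)$ of $L$ in $\ree$. In particular $\Gamma(X,Y)\lesssim\|X-Y\|^{-n}$. Off $\Sigma$ the coefficients are Lipschitz, so solutions have H\"older continuous gradient and $\nabla^2v,v_t\in L^2_{\rm loc}$, with scale invariant bounds \cite{LSU}. We also use the Poincar\'e inequality: if $v_t=\dv F$ in a ball $B$ of radius $\rho$, then
\begin{equation}\label{eq:poincare}
\inf_c\int_B|v-c|^2\lesssim\rho^2\int_B(|\nabla v|^2+|F|^2).
\end{equation}

The kernel $\Gamma$ is the transition density of a strong Markov process with continuous paths, running backwards in time. The \emph{parabolic measure} $\omega^X$ is the law of the first point of $\Sigma$ on the path started at $X\in\ree$. Its mass is at most $1$, and for $X\in\Omega$ it is the usual parabolic measure. With no regularity assumption, $X\mapsto\int h\,d\omega^X$ is a solution off $\Sigma$ for each bounded Borel $h$, and the Green function
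\[
G(X,Y)=\Gamma(X,Y)-\int\Gamma(Z,Y)\,d\omega^X(Z)
\]
is non-negative.

For $Z\in\Sigma$ and $s<\diam\Sigma$, let $h_{Z,s}=s^{-1}\int_{B(Z,s)}\Gamma(\cdot,Y)\,d\sigma(Y)$. By p-ADR this function is continuous. It is a solution off $\Sigma$ and vanishes at infinity. So, by optional stopping and the Gaussian bounds,
\begin{equation}\label{eq:potential}
\begin{gathered}
h_{Z,s}(X)=\int h_{Z,s}\,d\omega^X,\qquad 0\le h_{Z,s}(X)\lesssim\min\{1,\ s^n\|X-Z\|^{-n}\},\\
h_{Z,s}(X)\ge c_K\quad\text{if }X\in B(Z,Ks)\text{ and }t(X)\ge t(Z)+2s^2.
\end{gathered}
\end{equation}

\subsection{Integration by parts along level sets}\label{sub:ibp}

Let $u\approx\delta$ be a function on an open set $\cR\subset\ree\setminus\Sigma$, with $\nabla^2u,u_t\in L^2_{\rm loc}$. Suppose that $p=\nabla u$ is continuous and $|p|\approx1$. Write
\[
\nu=\frac p{|p|},\qquad f=\Phi(p,A):=\frac{Ap\cdot p}{|p|},\qquad F=Ap=f\nu+T,\qquad \cD=|\nabla p|+|\nabla A|.
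\]
Thus $T\cdot p=0$. We call $f$ the \emph{flux}. An expression is \emph{tangential} if it is a finite sum of terms $V\cdot\nabla G$, where $V$ and $G$ are smooth functions of $(p,A)$ and $V\cdot p=0$. With $e_j'=e_j-\nu_j\nu$, the symmetry of $\nabla p$ gives
\begin{equation}\label{eq:tang}
\dv\nu=\sum_j\partial_{e_j'}\nu_j,\qquad \partial_\nu\nu_j=\partial_{e_j'}\log|p|,\qquad \dv T=\sum_j\partial_{e_j'}T_j-\partial_T\log|p|.
\end{equation}
These three expressions are tangential. Hence so is $\dv F-\partial_\nu f=f\dv\nu+\dv T$.

Fix a Whitney decomposition of $\ree\setminus\Sigma$ into parabolic cubes $I$, with $\ell(I)$ a small multiple of $\dist(I,\Sigma)$, and a smooth partition of unity $\{\varphi_I\}$ adapted to it. Let $I^*$ be a fixed dilate of $I$ containing its neighbors, and put
\[
\cO(W)=\sum_I\ell(I)^{-1}\inf_c\int_{I^*}|W-c|^2.
\]

\begin{lemma}[Null forms]\label{lem:null}
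\emph{(a)} If $V$ is bounded with compact support in $\cR$, $V\cdot p=0$, and $\nabla V,\nabla G\in L^2_{\rm loc}$, then
\[
\Big|\int V\cdot\nabla G\Big|\lesssim\int u\,(|\nabla V|+|V||\nabla p|)\,|\nabla G|.
\]
\emph{(b)} Let $G$ be locally Lipschitz, and let $w$ be bounded with compact support. Suppose that every $I^*$ meeting this support lies in $\cR$. Then
\[
\Big|\int u\,w\,G_t\Big|^2\lesssim\Big(\int_\cR u|\nabla G|^2+u^3G_t^2\Big)\Big(\cO\big(wp/|p|^2\big)+\|w\|_\infty^2\int_\cR u\,u_t^2\Big).
\]
\end{lemma}

\begin{proof}
For (a), the matrix $\Theta^{ij}=(\nu_iV_j-V_i\nu_j)/|p|$ is antisymmetric, and $V\cdot\nabla G=\Theta^{ij}\partial_iu\,\partial_jG$. So the integral equals $-\int u\,\partial_i\Theta^{ij}\partial_jG$.

For (b), let $W=wp/|p|^2$ and $\widetilde W=\sum_I\varphi_I\fint_IW$. Then
\[
\int\big(u^{-1}|W-\widetilde W|^2+u|\nabla\widetilde W|^2+u^3|\widetilde W_t|^2\big)\lesssim\cO(W).
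\]
Since $uw=W\cdot\nabla(u^2/2)$, two integrations by parts give
\[
\int uwG_t=\int u\,(W-\widetilde W)\cdot p\,G_t+\int\frac{u^2}2\big(\widetilde W_t\cdot\nabla G-G_t\dv\widetilde W\big)+\int u\,u_t\,\widetilde W\cdot\nabla G.
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\section{The corona decomposition for the parabolic measure}\label{sec:corona}

\begin{definition}[Corona decomposition]\label{def:corona}
Parabolic measure \emph{admits a corona decomposition} if there is $C$ with the following property. Each $\D(Q^0)$ is a disjoint union of trees $\bS$ with $\sum_\bS\sigma(Q(\bS))\le C\sigma(Q^0)$. Each tree with more than one cube has a pole $O\in\Omega$, with $\delta(O)\ge\ell(Q(\bS))/C$, such that $\mu=\sigma(Q(\bS))\,\omega^O$ satisfies
\[
C^{-1}\sigma(Q)\le\mu(Q)\le\mu(B_Q)\le C\sigma(Q),\qquad Q\in\bS.
\]
\end{definition}

The trees with a single cube play the role of the usual bad cubes. Nothing is required of the time coordinate of the pole.

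\begin{lemma}[Oscillating solutions]\label{lem:osc}
Let $\Omega$ have interior corkscrews. There are structural $c,\eta_0>0$ such that each $Q\in\D$ has a pole $O_Q\in\Omega$ with $\delta(O_Q)\ge c\ell(Q)$, a function $0\le h_Q\lesssim1_Q$, and a set $V_Q\subset\Omega\cap B_Q\cap\{\delta\ge c\ell(Q)\}$, with the following property. If $\omega^{O_Q}(E)\le2\eta_0$, then $v(X)=\int_{\Sigma\setminus E}h_Q\,d\omega^X$ satisfies
\[
\int_{V_Q}|\nabla v|^2\delta\ge c\,\sigma(Q).
\]
In particular $\omega^{O_Q}(Q)>2\eta_0$.
\end{lemma}

\begin{proof}
Let $r$ be a small multiple of $\ell(Q)$, so that $\Sigma\cap B(Z_Q,10r)\subset Q$. By \eqref{eq:twopoints} there are $Z,Z'\in\Sigma\cap B(Z_Q,r)$ with $t(Z')-t(Z)\ge(ar)^2$. Let $Y_2$ be a corkscrew point for $B(Z',ar/2)$. Then $\delta(Y_2)\gtrsim r$ and $t(Y_2)-t(Z)\gtrsim r^2$. So the segment from $Y_2$ to $Z$ moves in space with speed at most $C/r$.

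Let $s=br$ with $b$ small. Follow the segment from $Y_2$ to the first point $Y_0$ where $\delta=s$, and choose $Z_0\in\Sigma$ with $\|Y_0-Z_0\|=s$. Let $Y_1$ be the point of the segment at time $t(Y_0)+4s^2$. It lies between $Y_0$ and $Y_2$, and $\|Y_1-Z_0\|\lesssim s$. By \eqref{eq:potential}, $h=h_{Z_0,s}$ satisfies $h(Y_1)\ge c_1$, while $h\le Cb^n$ at $Y_2$ and on $\Sigma\setminus Q$. Here $c_1$ and $C$ do not depend on $b$. Put $h_Q=h1_Q$ and fix $b$ so small that
\[
\int h_Q\,d\omega^{Y_1}-\int h_Q\,d\omega^{Y_2}\ge c_1/2.
\]

Let $O_Q=Y_2+(0,\delta(Y_2)^2/4)$. Time increases along the segment from $Y_1$ to $Y_2$, and $\delta\ge s$ on it. So Harnack's inequality gives $\omega^{Y_1}+\omega^{Y_2}\le C\omega^{O_Q}$. For small $\eta_0$ it follows that $v(Y_1)-v(Y_2)\ge c_1/4$. Let $V_Q$ be the $s/2$-neighborhood of this segment. By \eqref{eq:poincare} and local boundedness, used along a chain of balls, $|v(Y_1)-v(Y_2)|^2\lesssim r^{-n}\int_{V_Q}|\nabla v|^2$. This proves the estimate. The last assertion follows by considering $E=Q$.
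\end{proof}

\begin{theorem}[p-CME implies a corona decomposition]\label{th:corona}
Let $\Omega$ have interior corkscrews and p-ADR boundary. If p-CME holds for $L$, or if $\omega$ is weak-$A_\infty$, then $\omega$ admits a corona decomposition.
\end{theorem}

\begin{proof}
Let $N>1$ be large. Given $Q$, stop at the maximal cubes $Q'\in\D(Q)$ for which
\[
\omega^{O_Q}(Q')<\eta_0\frac{\sigma(Q')}{\sigma(Q)}\qquad\text{or}\qquad\omega^{O_Q}(B_{Q'})>N\frac{\sigma(Q')}{\sigma(Q)}.
\]
Let $\LD(Q)$ consist of those of the first kind, and $\HD(Q)$ of the others. The cube $Q$ itself is not stopped. The cubes above the stopping cubes form a tree with the required bounds. Start at $Q^0$ and repeat the construction in each stopping cube. It remains to pack the top cubes.

The union $E_Q$ of $\LD(Q)$ satisfies $\omega^{O_Q}(E_Q)\le\eta_0$. The weak $(1,1)$ bound for the maximal function gives $\sum_{\HD(Q)}\sigma(Q')\le CN^{-1}\sigma(Q)$. Let $\cF(R)$ be the smallest family that contains $R$ and is closed under $Q\mapsto\LD(Q)$. The sets $Q\setminus E_Q$, $Q\in\cF(R)$, are disjoint. We claim that
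\begin{equation}\label{eq:LD}
\sum_{Q\in\cF(R)}\sigma(Q)\le C_1\sigma(R),\qquad\text{with $C_1$ independent of $N$.}
\end{equation}
Assume p-CME, and let $v_Q$ be the solution of Lemma~\ref{lem:osc} with $E=E_Q$. Every finite sum $v=\sum\pm v_Q$ over $\cF(R)$ is bounded by a structural constant, and the sets $V_Q$ have bounded overlap. Averaging over the signs,
\[
\sum\sigma(Q)\lesssim\sum\int_{V_Q}|\nabla v_Q|^2\delta\le\mathbb E\sum\int_{V_Q}|\nabla v|^2\delta\lesssim\sigma(R).
\]
Assume instead that $\omega$ is weak-$A_\infty$, and cover $Q$ by boundedly many balls of radius $c\ell(Q)/4$. Since $\omega^{O_Q}(Q\setminus E_Q)\ge\eta_0$, we get $\sigma(Q\setminus E_Q)\gtrsim\sigma(Q)$. So \eqref{eq:LD} holds in both cases.

Let $\mathcal H_0=\{Q^0\}$, and let $\mathcal H_{k+1}$ be the union of the families $\HD(Q)$ with $Q\in\cF(R)$, $R\in\mathcal H_k$. Then $\sum_{\mathcal H_{k+1}}\sigma(R)\le CC_1N^{-1}\sum_{\mathcal H_k}\sigma(R)$. Every top cube belongs to some $\cF(R)$ with $R\in\bigcup_k\mathcal H_k$. Take $N=2CC_1$ and sum, using \eqref{eq:LD} once more.
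\end{proof}

From now until the proof of Theorem~\ref{th:main2}, we assume only the hypotheses of that theorem. Fix a tree $\bS$ of the corona decomposition, with top $R$, pole $O$ and measure $\mu$. Put $u=\sigma(R)G(O,\cdot)$.

\begin{lemma}[Linear growth of the Green function]\label{lem:green}
If $Z\in\Sigma$ and $Cd_\bS(Z)\le\rho\le\ell(R)/C$, then
\begin{equation}\label{eq:linear}
\sup_{B(Z,\rho)}u\approx\rho.
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis gives $\mu(B(Z,\rho/2))\gtrsim\rho^{n+1}$, and $\mu(B(Z,s))\lesssim s^{n+1}$ for all $s\ge\rho$. Write $m(s)=\sup_{B(Z,s)}u$. Away from $O$, the function $u$ is a bounded non-negative subsolution of the adjoint equation, and $L^*u=-\mu$. Testing with a cut-off and using Caccioppoli's inequality gives $\mu(B(Z,\rho/2))\lesssim\rho^nm(\rho)$. This is the lower bound.

Fix a large $K$, and let $\rho\le s\le c_K\ell(R)$. Let $Y\in\overline{B(Z,Ks)}$ have time $t(Z)+4s^2$. By \eqref{eq:potential}, there is $K'$ depending on $K$ such that $\omega^X(B(Z,K's))\ge c_K$ for all $X\in\overline{B(Y,s)}$. Also $G(X,Y)\lesssim s^{-n}$ for $X\notin B(Y,s)$. Stopping the process when it reaches $\Sigma\cup\overline{B(Y,s)}$, we obtain
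\[
u(Y)\le C_Ks^{-n}\mu(B(Z,K's))\le C_Ks.
\]
Now apply the maximum principle to $u$ in $B(Z,Ks)\cap\{t<t(Z)+4s^2\}$. We have just bounded $u$ on the top face. From a point of $B(Z,s)$, the lateral boundary has adjoint parabolic measure at most $Ce^{-cK^2}$, by the Gaussian bounds. Thus
\[
m(s)\le C_Ks+Ce^{-cK^2}m(2Ks).
\]
Choose $K$ with $Ce^{-cK^2}\le1/4K$. Iterate up to a scale comparable to $\ell(R)$, where $u\le\sigma(R)\Gamma(O,\cdot)\lesssim\ell(R)$.
\end{proof}

Let $0<\tau<1$ be small. Call $Q\in\bS$ \emph{$\tau$-regular} if $\ell(Q)\le\tau^2\ell(R)$ and \eqref{eq:linear} holds for all $Z\in\Sigma\cap B(Z_Q,\ell(Q)/\tau)$ and $\tau\ell(Q)\le\rho\le\ell(Q)/\tau$. Put
\[
\alpha(Q)^2=\ell(Q)^{-n-1}\int_{B(Z_Q,\ell(Q)/\tau)\cap\{\delta\ge\tau\ell(Q)\}}\big(\delta|\nabla A|^2+\delta^3|A_t|^2\big).
\]
A tree $\bT\subset\bS$ is \emph{$\tau$-regular} if all of its cubes are, and $\sum_{Q\in\bT}\alpha(Q)^21_Q\le\tau$ everywhere.

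\begin{lemma}[Regular trees]\label{lem:regular}
$\bS$ is a disjoint union of $\tau$-regular trees and single cubes. The measures of the top cubes and of the single cubes have sum at most $C_\tau\sigma(R)$.
\end{lemma}

\begin{proof}
Let $b_Q=\alpha(Q)^2$ if $Q$ is $\tau$-regular, and $b_Q=1$ otherwise. By Lemma~\ref{lem:green}, Lemma~\ref{lem:pack}(a) and the DKP condition, $\sum_\bS b_Q\sigma(Q)\le C_\tau\sigma(R)$. Starting from $R$, stop at the maximal cubes of $\bS$ at which the sum of $b_Q$ along the branch exceeds $\tau$. Make these single cubes, and start again from their children in $\bS$. The measures of all the stopping cubes have sum at most $\tau^{-1}\sum_\bS b_Q\sigma(Q)$.
\end{proof}

Theorem~\ref{th:main2} is thus reduced to the following statement.

\begin{proposition}[Regular trees have square summable $\beta$-numbers]\label{prop:tree}
There is a structural $\tau>0$ such that every $\tau$-regular tree $\bT$ satisfies $\sum_{Q\in\bT}\beta(Q)^2\sigma(Q)\lesssim\sigma(Q(\bT))$.
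\end{proposition}

The geometric notions above and the DKP condition are invariant under $t\mapsto-t$ and $A\mapsto A^T$. \emph{In the proof of Proposition~\ref{prop:tree} we make these replacements.} Thus $u\ge0$ solves
\[
u_t=\dv A\nabla u\qquad\text{off }\Sigma.
\]
All points that we consider are within $C\tau\ell(R)$ of $\Sigma$, hence far from the pole.

\section{Flat points}\label{sec:flat}

A \emph{model} is a function $U\ge0$ on $\ree$, Lipschitz for $\|\cdot\|$ with a fixed structural constant, that solves $U_t=\dv A\nabla U$ in $\{U>0\}$. Here $A$ is required to be locally constant in $\{U>0\}$, with the given ellipticity. Fix a structural $\lambda_1$ such that the flux of every model is at most $\lambda_1/2$.

\begin{lemma}[Compactness]\label{lem:compact}
Let $Q_k$ belong to $\tau_k$-regular trees, for data $(\Sigma_k,A_k,u_k)$ with the same structural constants, where $\tau_k\to0$. Translate and rescale, by $u\mapsto\rho^{-1}u(\rho x,\rho^2t)$, so that $Z_{Q_k}=0$ and $\ell(Q_k)=1$. Then a subsequence of $u_k$ converges locally uniformly to a model $U$. Each compact subset of $\{U>0\}$ eventually avoids $\Sigma_k$, and $\nabla u_k$ and $A_k$ converge uniformly on it.
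\end{lemma}

\begin{proof}
Pass to a subsequence along which $\Sigma_k$ converges locally to a closed set $\Sigma_\infty$. By \eqref{eq:linear}, $u_k\lesssim\delta_k+\tau_k$ on $B(0,1/4\tau_k)$. Interior estimates give convergence of $u_k$, $\nabla u_k$ and $A_k$ off $\Sigma_\infty$. The limit of $A_k$ is locally constant there, because $\alpha(Q_k)\to0$. The bound near $\Sigma_k$ gives locally uniform convergence everywhere, and $U\lesssim\dist(\cdot,\Sigma_\infty)$. Interior estimates then show that $U$ is Lipschitz.
\end{proof}

If $X\notin\Sigma$ and $r=u(X)>0$, let $P_X$ be the $t$-independent affine function with $P_X(X)=u(X)$ and $\nabla P_X=\nabla u(X)$. Put
\[
W_m(X)=\{Y\in B(X,mr):P_X(Y)>r/m\},\qquad X^+=X+(0,r^2).
\]

\begin{definition}[Flat points]
Let $\eps<1/m$. The point $X$ is \emph{$(m,\eps)$-flat} if $W_m(X)\cap\Sigma=\emptyset$ and
\[
u\ge P_X-\eps r\ \text{ in }B(X,mr),\qquad \frac{|u-P_X|}r+|\nabla u-\nabla P_X|+|A-A(X)|\le\eps\ \text{ in }W_m(X).
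\]
For models we use the same definition, without the condition on $\Sigma$.
\end{definition}

On the far side of the plane $\{P_X=0\}$ nothing is required. Under the convergence in Lemma~\ref{lem:compact}, flatness passes to the limit. Conversely, points tending to a $(2m,\eps/2)$-flat point of the limit are eventually $(m,\eps)$-flat.

\begin{lemma}[Touching produces flat points]\label{lem:touch}
Let $U$ be a model. Let $W$ be smooth near $Z$, with $W(Z)=U(Z)=0$ and $\nabla W(Z)\ne0$. Suppose that $W\le U$ near $Z$ for $t\le t(Z)$, and let $A_0$ be the constant value of $A$ on the part of this backward neighborhood where $W>0$. Then, for all $m$ and $\eps$ and all $\lambda<\Phi(\nabla W(Z),A_0)$, there are $(m,\eps)$-flat points with flux greater than $\lambda$ arbitrarily close to $Z$.
\end{lemma}

\begin{proof}
Assume $Z=0$ and $\nabla W(0)=c_1e_n$ with $c_1>0$. The set $\mathcal K$ of blow-up limits of $U$ at $0$ is compact, and contains the blow-up limits of its elements. Each $V\in\mathcal K$ satisfies $V\ge c_1x_n$ for $t\le0$, and solves the $A_0$-equation in $\{x_n>0,\ t<0\}$. Choose $V\in\mathcal K$ and $c\ge c_1$ such that $V\ge cx_n$ in this set, with $c$ as large as possible.

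If $V-cx_n$ were positive somewhere in that set, the strong maximum principle and Hopf's lemma would give $V\ge(c+c')x_n$ near $0$ for $x_n>0$, $t\le0$, with $c'>0$. A blow-up of $V$ would then contradict the choice of $c$. So $V=cx_n$ in $\{x_n>0,\ t<0\}$. For large $T$, the point $(e_n,-T)$ is therefore $(2m,0)$-flat for $V$, with flux $\Phi(ce_n,A_0)>\lambda$. The rescalings of $U$ that converge to $V$ provide the required points.
\end{proof}

\begin{lemma}[A first flat point]\label{lem:first}
There is a structural $\lambda_0>0$ with the following property. Given $\theta\in(0,1)$ and $R_0\ge1$, if $\tau$ is small enough, then each cube $Q$ of a $\tau$-regular tree has a $(\theta^{-1},\theta^2)$-flat point $X$ with
\[
\lambda_0\le f(X)\le\lambda_1,\qquad u(X)\ge\tau\ell(Q),\qquad B(X,R_0u(X))\subset B(Z_Q,c_0\ell(Q)).
\]
\end{lemma}

\begin{proof}
Suppose not, and pass to a model $U$ by Lemma~\ref{lem:compact}. By \eqref{eq:twopoints} and \eqref{eq:linear}, there are $X_1,Z_1\in B(0,c_0/2)$ with $U(X_1)\ge c$, $U(Z_1)=0$ and $t(Z_1)-t(X_1)\ge c$. Let $(\xi(t),t)$ parametrize the segment between them, and for $t(X_1)\le t\le t(Z_1)$ set
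\[
W=c'e^{-k'(t-t(X_1))}\big(e^{-k|x-\xi(t)|^2}-e^{-k\rho^2}\big).
\]
Take $\rho$ and $c'$ small, so that $W<U$ on $\{W\ge0\}$ at time $t(X_1)$. Take $k$ large and then $k'$ large. Then $W$ is a strict subsolution on $\{W\ge0\}$, for every constant matrix with the given ellipticity: $k$ takes care of $|x-\xi(t)|\ge\rho/2$, and $k'$ of the rest. All these constants are structural.

Since $W(Z_1)>U(Z_1)$, there is a last time up to which $W\le U$. At that time $W=U\ge0$ at some point $Z$. The common value is $0$, because $W$ is a strict subsolution. Hence $|\nabla W(Z)|\gtrsim1$, and the flux of $W$ at $Z$ is at least $2\lambda_0$ for a structural $\lambda_0$. Lemma~\ref{lem:touch} gives flat points of $U$ near $Z$ with flux greater than $\lambda_0$ and with $U$ as small as we like. They yield the required points for $u_k$, a contradiction.
\end{proof}

We call a point \emph{very flat} if it is $(\theta^{-1},\theta^2)$-flat and its flux lies in $[\lambda_0,\lambda_1]$. The parameter $\theta$ will be fixed later. We record that, for a structural $C_0$,
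\begin{equation}\label{eq:near}
\delta(X)\le C_0u(X)\qquad\text{if $X$ is $(m,\eps)$-flat, $m$ is large, and $f(X)\ge\lambda_0/2$.}
\end{equation}
Indeed, let $r=u(X)$. There is $Y\in W_m(X)$ at time $t(X)+r^2$, with $\|Y-X\|\lesssim r$ and $u(Y)\le3r/m$. If $\delta(X)/r$ were large, Harnack's inequality would give $r\lesssim u(Y)$, which is false for large $m$.

\section{Persistence of flatness}\label{sec:persist}

We begin with a linear lemma. Let $\HH=\{x_n>0\}\subset\R^n$, and let $\gamma=(\gamma',1)$. Write $E_t$ for the heat kernel and $\xi^*$ for the reflection of $\xi$ in $\partial\HH$. The heat semigroup $\cS_t$ in $\HH$ with boundary condition $\partial_\gamma=0$ has the kernel
\[
k_t(x,\xi)=E_t(x-\xi)-E_t(x-\xi^*)-2\int_0^\infty\partial_nE_t(x-\xi^*+s\gamma)\,ds.
\]
This kernel is positive and continuous up to the boundary, has Gaussian upper bounds, and is invariant under translations along $\partial\HH$. The semigroup fixes the affine functions annihilated by $\partial_\gamma$. For $q(x)=|x'-x_n\gamma'|^2+x_n^2$ we have $\cS_tq=q+t\Delta q$.

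\begin{lemma}[One-sided oblique condition]\label{lem:linear}
Let $w:\overline\HH\times\R\to(-\infty,\infty]$ be lower semicontinuous, and caloric in $\HH\times\R$. Suppose that $w(Z)\ge-C(1+\|Z\|)^{3/2}$ everywhere, and that $w(2^j\xi_0,4^j)\le C2^{3j/2}$ for $j\ge1$, where $\xi_0\in\HH$. Suppose also that, for smooth $\phi$, the function $w-\phi$ has no finite local minimum at a boundary point where $\phi_t<\Delta\phi$ and $\partial_\gamma\phi>0$. Then
\begin{equation}\label{eq:excessive}
w(\cdot,t)\ge\cS_{t-t_0}w(\cdot,t_0)\quad\text{in }\overline\HH\text{ for }t>t_0,
\end{equation}
and $\partial_\gamma w\le0$ in $\HH\times\R$.
\end{lemma}

\begin{proof}
Fix $t_0<t_1$. For large $C'$, the function $V=w+C'(1+q+(t-t_0)\Delta q)$ is non-negative on $\overline\HH\times[t_0,t_1]$ and tends to infinity with $|x|$. Let $h\in C_c^\infty(\HH)$ satisfy $0\le h\le V(\cdot,t_0)$. For $s>0$, consider
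\[
V-\cS_{t-t_0}h+s\Big(e^{-x_n}+2(t-t_0)+\frac1{t_1-t}\Big).
\]
If this function took a negative value, it would attain a negative minimum at a time in $(t_0,t_1)$. The minimum is not interior, since the function is strictly supercaloric. It is not on the boundary, by hypothesis. Letting $s\to0$ and $h\uparrow V(\cdot,t_0)$ proves \eqref{eq:excessive}.

Apply \eqref{eq:excessive} at $(2^j\xi_0,4^j)$, with $2\rho\le2^j<4\rho$. Positivity and scaling of the kernel give
\begin{equation}\label{eq:L1}
\int_{\HH\cap\{|x|<\rho\}}|w(x,t)|\,dx\lesssim\rho^{n+3/2},\qquad\rho\ge1,\ |t|\le\rho^2.
\end{equation}
Let $\tilde w$ be a mollification of $w$ in the variables $(x',t)$. It is caloric and satisfies \eqref{eq:excessive} and \eqref{eq:L1}. All its derivatives in $(x',t)$ are integrable in $x_n$ up to $0$, and $\partial_n^2\tilde w=\tilde w_t-\Delta_{x'}\tilde w$. So $\tilde w$ extends smoothly to the boundary, with derivatives of polynomial growth.

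Let $x\in\partial\HH$. By scaling, $(\cS_sx_n)(x)=c\sqrt s$ with $c>0$. Taylor expansion of both sides of \eqref{eq:excessive} gives
\[
\tilde w(x,t)+O(s)=\tilde w(x,t+s)\ge\tilde w(x,t)+c\sqrt s\,\partial_\gamma\tilde w(x,t)+O(s).
\]
Hence $\partial_\gamma\tilde w\le0$ on the boundary. Let $k^0_T$ be the Dirichlet heat kernel of $\HH$. By the maximum principle and an integration by parts,
\[
\partial_\gamma\tilde w(x,t)\le\int_\HH k^0_T(x,\xi)\,\partial_\gamma\tilde w(\xi,t-T)\,d\xi\le C\int_\HH|\nabla_\xi k^0_T(x,\xi)|\,|\tilde w(\xi,t-T)|\,d\xi.
\]
For large $T$ we have $|\nabla_\xi k^0_T|\lesssim x_nT^{-1-n/2}e^{-|\xi|^2/CT}$. So the right side is $O(T^{-1/4})$ by \eqref{eq:L1}. Let $T\to\infty$ and remove the mollification.
\end{proof}

We return to a $\tau$-regular tree $\bT$. Fix $\lambda\in[\lambda_0,2\lambda_1]$, a unit vector $e\in\R^n$, and parameters $M,\Lambda,\eta,H,\eps$. We call $X$ \emph{good} if it is $(M,\Lambda\eps)$-flat and
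\begin{equation}\label{eq:good}
-\Lambda\eps\le f-\lambda\le\eta\eps\ \text{ in }W_M(X),\qquad f\le f(X^+)+\frac\eps2\ \text{ in }B\Big(X^+,\frac{u(X)}\Lambda\Big).
\end{equation}
A good point $X$ with $u(X)=s\in2^{\mathbb Z}$ is
\begin{itemize}
\item an \emph{exit} if there is a cube $Q\notin\bT$ with $\ell(Q)=s$ and $\dist(X,Q)\le C_0s$;
\item a \emph{gain} if there is a very flat $Y\in B(X,2^{H+1}s)$ with $\tau s\le u(Y)\le s$ and $f(Y)\ge\lambda$;
\item a \emph{loss} if $f(X^+)\le\lambda-\eps$;
\item a \emph{tilt} if $|\nu(X)-e|\ge1/4$.
\end{itemize}

\begin{proposition}[Persistence of flatness]\label{prop:persist}
For each large $M$ there is $\Lambda$ with the following property. Given $\eta\in(0,1/2)$, there is $H\in\mathbb N$ such that, for all sufficiently small $\eps$, all $\theta\in(0,1)$, and all $\tau\le\tau_0(M,\eta,\eps,\theta)$, the following holds.

Let $X_1,\dots,X_H$ be good points on a line parallel to $e$, with $u(X_j)=2^js\in2^{\mathbb Z}$ and $X_j\in W_M(X_{j+1})$. Suppose that none of them is a loss or a tilt, and that $X_1$ is not an exit or a gain. Then the point $X_0\in W_M(X_1)$ of this line with $u(X_0)=s$ is good.
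\end{proposition}

It is essential that $\Lambda$ does not depend on $\eta$.

\begin{proof}
Normalize $s=1$.

\textbf{Step 1: reduction to models.} Say that a model is \emph{capped} in a ball if $\Phi(\nabla W(Z),A_0)\le\lambda$ whenever $W$, $Z$, $A_0$ are as in Lemma~\ref{lem:touch} and $Z$ lies in that ball. We will prove the following for suitable $\Lambda$ and $H$ and all small $\eps$.

\smallskip
$(\star)$ \emph{Let $U$ be a model capped in $B(X_1,2^H)$. Let $X_1,\dots,X_H$ be $(M,\Lambda\eps)$-flat points placed as in the statement, with $|f(X_j)-\lambda|\le\Lambda\eps$, $f(X_j^+)\ge\lambda-\eps$ and $|\nu(X_j)-e|\le1/4$. Then $X_0$ is $(2M,\Lambda\eps/2)$-flat, $-\Lambda\eps/2\le f-\lambda\le\eta\eps/2$ in $W_{2M}(X_0)$, and $f\le f(X_0^+)+\eps/4$ in $B(X_0^+,2/\Lambda)$.}
\smallskip

This suffices. Suppose that the proposition fails along a sequence $\tau_k\to0$. Since $X_1$ is not an exit, \eqref{eq:near} provides a cube of $\bT$ of size $2$ near $X_1$. So Lemma~\ref{lem:compact} gives a model. It is capped in $B(X_1,2^H)$, since otherwise Lemma~\ref{lem:touch} would make $X_1$ a gain for large $k$. The other hypotheses of $(\star)$ pass to the limit. Its conclusion holds with room to spare, so $X_0$ is good for large $k$, a contradiction.

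\textbf{Step 2: linearization.} Suppose that $(\star)$ fails for models $U_k$, with $\eps_k\to0$ and $H_k\to\infty$. The value of $\Lambda$ will be specified in Step 4. Let $A_k=A(X_1)$, and let $P_k$ be the positive multiple of $P_{X_1}$ whose flux is exactly $\lambda$. After a rigid motion, $P_k=c_kx_n$ with $c_k\approx1$, and the line passes through the origin. We may assume that $A_k\to A_0$, and that $c_k$, $\lambda$ and the points $X_j$ converge. The limit of $X_j^+$ has the form $(2^j\xi_0,4^j)$. Put
\[
v_k=(U_k-P_k)/\eps_k.
\]

Since $X_j\in W_M(X_{j+1})$, comparing consecutive tangent planes gives $|P_{X_j}-P_k|\le C\Lambda\eps_kj2^j$ on $B(0,C2^j)$. Flatness then yields
\[
v_k(Z)\ge-C\Lambda(1+\|Z\|)^{3/2}\ \text{ in }B(0,2^{H_k}),\qquad v_k(X_j^+)\le C\Lambda j2^j.
\]
In particular, $U_k>0$ and $A=A_k$ on each compact subset of $\HH\times\R$, for large $k$. By Harnack's inequality, a subsequence of $v_k$ converges there, with all derivatives, to a solution $v$ of $v_t=\dv A_0\nabla v$. The same argument at large scales shows that $|v|\le C_m\Lambda(1+\|Z\|)^{3/2}$ in each cone
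\[
\mathcal C_m=\{Z:\ x_n\ge(1+\|Z\|)/m\}.
\]
Hence $\nabla^2v\to0$ at infinity in each cone. Let $\gamma=\lim\nabla_p\Phi(c_ke_n,A_k)$. Then $|\gamma|\lesssim1$, and $\gamma_n\approx1$ by Euler's identity. Locally uniformly in $\HH\times\R$, the flux of $U_k$ is
\begin{equation}\label{eq:fluxlin}
f=\lambda+\eps_k\big(\partial_\gamma v+o(1)\big).
\end{equation}

\textbf{Step 3: the boundary condition.} Let $w(Z)=\liminf_{k\to\infty,\,Z'\to Z}v_k(Z')$. This function is lower semicontinuous. It equals $v$ for $x_n>0$, and it equals $+\infty$ for $x_n<0$ because $U_k\ge0$.

Suppose that $w-\phi$ has a finite local minimum at a point $Z$ with $x_n=0$, where $\phi$ is smooth and $\phi_t<\dv A_0\nabla\phi$ at $Z$. We may assume that the minimum is strict. Along a subsequence there are $Z_k\to Z$ and bounded constants $b_k$ such that $W_k=P_k+\eps_k(\phi+b_k)$ lies below $U_k$ in a fixed ball about $Z$, with equality at $Z_k$. The part of this ball where $W_k>0$ is connected, so $A=A_k$ on it. As $W_k$ is a strict subsolution near $Z$, we must have $U_k(Z_k)=0$. The cap gives $\Phi(\nabla W_k(Z_k),A_k)\le\lambda$. Dividing by $\eps_k$, we find $\partial_\gamma\phi(Z)\le0$.

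A linear change of spatial variables preserving $\HH$ turns $\dv A_0\nabla$ into $\Delta$. So Lemma~\ref{lem:linear} applies. It gives \eqref{eq:excessive} and $\partial_\gamma v\le0$.

\textbf{Step 4: bounds independent of $\Lambda$.} By \eqref{eq:fluxlin}, $\partial_\gamma v(2^j\xi_0,4^j)\ge-1$ for all $j\ge1$. Harnack's inequality for $-\partial_\gamma v$ gives $|\partial_\gamma v|\le C_m$ in $\mathcal C_m$. Here and below the constants do not depend on $\Lambda$. Interior estimates give $|\partial_\gamma\nabla^2v|\le C_mx_n^{-2}$ in $\mathcal C_m$. Integrating along the rays $Z+s\gamma$, on which $\nabla^2v\to0$, we get $|\nabla^2v|+|v_t|\le C_m/x_n$.

Let $P$ be the $t$-independent tangent plane of $v$ at the limit of $X_0$. It follows that
\begin{equation}\label{eq:vP}
|v-P|+|\nabla v-\nabla P|\le C_m(1+\|Z\|)^{3/2}\quad\text{in }\mathcal C_m,\qquad|\partial_\gamma P|\le C.
\end{equation}
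For any $Z\in\HH\times\R$, monotonicity gives $v(Z)\ge v(Z+(1+\|Z\|)\gamma)$, and the last point lies in a fixed cone. Thus $v\ge P-C(1+\|Z\|)^{3/2}$ in all of $\HH\times\R$. The plane $P$ is the sum of a function fixed by the semigroup and a bounded multiple of $x_n$. So \eqref{eq:excessive} with $t-t_0=1$ gives $w\ge P-C_M$ in $B(X_0,3M)$, including the points with $x_n\le0$. Therefore
\[
U_k\ge P_k+\eps_k(P-C_M-1)\quad\text{in }B(X_0,2M)\text{ for large }k.
\]
Finally, $P_{X_0}=P_k+\eps_k(P+o(1))$. Combine this with the last display, \eqref{eq:vP}, \eqref{eq:fluxlin}, and the bounds $-C_m\le\partial_\gamma v\le0$ and $|\nabla\partial_\gamma v|+|\partial_t\partial_\gamma v|\le C_m$ in $\mathcal C_m$. If $\Lambda$ is large in terms of $M$, all the conclusions of $(\star)$ hold for large $k$. This is the desired contradiction.
\end{proof}

\section{The stopping time argument}\label{sec:stop}

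We use large structural constants $K,m,M,C_2$ and a small structural constant $\kappa$, chosen in this order, and $\Lambda=\Lambda(M)$. After these we choose $\eta,H,\eps,\theta,\tau$, again in order. Implicit constants may depend on the first group, but not on the second.

\begin{proposition}[One stage of the induction]\label{prop:stage}
Let $X_*$ be very flat, with $\lambda-\eta\eps\le f(X_*)<\lambda$. Let $r\in2^{\mathbb Z}$ satisfy $r\le u(X_*)<2r$, and suppose that a cube of $\bT$ of size $r$ lies within $2C_0r$ of $X_*$. Let $e=\nu(X_*)$, and let $\pi$ be the projection of $\ree$ along $e$ onto $\R^{n-1}\times\R$. There is a set $\cV\subset B(X_*,Cr)$ of good points, with $u\le16r$ on $\cV$, such that the function
\[
D(Y)=\inf_{X\in\cV}\big(\|Y-X\|+u(X)\big),\qquad Y\in\Sigma,
\]
has the following properties.
\begin{enumerate}
\item The family $\cF=\{Q\in\D:\ \inf_QD<\ell(Q)\le r\}$ satisfies $\sum_{Q\in\cF}\beta(Q)^2\sigma(Q)\lesssim r^{n+1}$.
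\item The set $\pi(\{D=0\})$ and the projections of the balls $B(X,2u(X)/\kappa)$, where $X\in\cV$ is an exit or a gain, together cover a set of measure at least $cr^{n+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the stopping rule.} Write $z=(x',t)$ for points of $\R^{n-1}\times\R$. Let $\Delta(z,\rho)$ denote parabolic balls there, and put $\Delta=\Delta(\pi X_*,r/\kappa^2)$. For $z$ in the double of $\Delta$ and $r/100\le s\le2^Hr$, there is one point $X(s,z)\in W_{1/\theta}(X_*)$ over $z$ at which $u=s$. For small $\theta$ these points are good, and none is a loss or a tilt. For smaller $s$, let $X(s,z)$ be the first point with $u=s$ that we meet when descending the line $\pi^{-1}(z)$.

For $z\in\Delta$, visit $X(s,z)$ for $s=r,r/2,r/4,\dots$, and stop at the first exit, gain, loss or tilt. Let $s(z)$ be the value of $s$ at which we stop, and $s(z)=0$ if we never do. By Proposition~\ref{prop:persist}, every visited point is good, including the last. Each satisfies $|\nu-e|\le1/3$, and lies within $Cs$ of a cube of $\bT$ of size comparable to $s$.

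Let $X=X(s,z)$ be visited and $Y\in W_{M/C}(X)$. The upward ray from $Y$ stays in the sets $W_M(X(2^js,z))$, $j\ge0$, until $u\ge r$. So $\partial_eu\approx1$ along it, and
\begin{equation}\label{eq:branch}
Y=X(u(Y),\pi Y).
\end{equation}

Put $s(z)=16r$ for $z\notin\Delta$, and define
\[
d(x',t)=\sup_{z_1=(x_1',t_1):\ s(z_1)>0}\Big(s(z_1)-\kappa|x'-x_1'|-\kappa^2\frac{|t-t_1|}{s(z_1)}\Big)_+.
\]
Then $d\ge s$, $d$ is $2\kappa$-Lipschitz for $\|\cdot\|$, and $|d_t|\le\kappa^2/d$ where $d>0$. Call $z$ \emph{visible} if $0<d(z)\le2s(z)$. If $s(z)>0$ and $z$ is not visible, there is $z_1$ with $s(z_1)>2s(z)$ and $\|z-z_1\|<s(z_1)/\kappa$. Iterating, we see that
\begin{equation}\label{eq:cover}
\{d>0\}\subset\bigcup_{z\text{ visible}}\Delta(z,2s(z)/\kappa).
\end{equation}
Let $\cV$ be the set of points $X(s,z)$ with $z\in\Delta$, $s\in2^{\mathbb Z}$ and $\max\{s(z),d(z)/2\}\le s\le16r$.

\textbf{Step 2: the cut-off.} Fix a small $\rho>0$ and put $d_\rho=\max\{d,\rho\}$. No estimate will depend on $\rho$. Let $\cR$ be the union of the sets $W_m(X)$ over $X\in\cV$ with $u(X)\ge\rho/2$. On $\cR$ we have $|p|\approx1$, $\partial_eu\approx1$, and $u\gtrsim d_\rho\circ\pi$. We also have $u\approx\delta$, by \eqref{eq:linear} and \eqref{eq:near}. We use the notation of Subsection~\ref{sub:ibp}. The equation gives $|u_t|\lesssim\cD$.

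Choose smooth monotone functions $\zeta,\zeta_1:\R\to[0,1]$. Let $\zeta=0$ on $(-\infty,1/4]$, $\zeta=1$ on $[2,\infty)$, and $\zeta'>0$ in between. Let $\zeta_1=1$ on $(-\infty,1]$ and $\zeta_1=0$ on $[2,\infty)$. On $\cR$ define
\[
\chi=\zeta\big(u/(d_\rho\circ\pi)\big)\,\zeta_1(u/r),
\]
and put $\chi=0$ elsewhere. By \eqref{eq:branch}, $\chi$ has compact support in $\cR$, and every $I^*$ meeting this support lies in $\cR$ if $m$ is large. From now on we write $d_\rho$ for $d_\rho\circ\pi$.

Let $\cR_0$ be the part of $\cR$ where $C_2d_\rho\le u\le r/C_2$, and let $\cL=\cR\setminus\cR_0$. Then $|\nabla\chi|\lesssim u^{-1}1_\cL$. On $\cL$, either $u\approx d_\rho$ or $u\approx r$. Integrating first along vertical lines gives the first of the estimates
\begin{equation}\label{eq:layer}
\int_\cL u^{-1}\lesssim r^{n+1},\qquad\int_\cL u\cD^2\lesssim\eps^2r^{n+1},\qquad\cA:=\int_\cR\big(u|\nabla A|^2+u^3|A_t|^2\big)\lesssim\tau r^{n+1}.
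\end{equation}
The third follows from the $\tau$-regularity of $\bT$. For the second, note that
\begin{equation}\label{eq:p}
\partial_tp_k=\dv(\partial_kF)=\dv\big(A\nabla p_k+(\partial_kA)p\big).
\end{equation}
So Caccioppoli's inequality and flatness give $\fint_{B(Y,cu(Y))}u^2\cD^2\lesssim\eps^2+\tau\lesssim\eps^2$ for $Y\in\cR$. Now cover $\cL$ by such balls.

\textbf{Step 3: the flux controls the Hessian.} We claim that
\begin{equation}\label{eq:coercive}
\cQ:=\int_\cR u\cD^2\lesssim\int u\chi^2|\nabla f|^2+\eps^2r^{n+1}.
\end{equation}
Let $\gamma=\nabla_p\Phi(p,A)$, so that $\gamma\cdot p=f$. By the chain rule and the symmetry of $\nabla p$,
\begin{equation}\label{eq:chain}
\partial_jf=\partial_\gamma p_j+(\partial_jA)p\cdot\nu.
\end{equation}

Let $X\in\cR$ satisfy $C_2d_\rho/2\le u\le2r/C_2$. Put $s=u(X)$, $\gamma_0=\gamma(X)$, $B=B(X,cs)$ and $B'=B+Ks\gamma_0$. The tube $\mathcal T$ swept out between $B$ and $B'$ lies in $\{\chi=1\}$, by the choice of $M$, $C_2$ and $\kappa$. On $\mathcal T$, flatness and \eqref{eq:chain} give $|\partial_{\gamma_0}p|\lesssim|\nabla f|+|\nabla A|+\eps|\nabla p|$. Write
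\[
p(Y)=p(Y+Ks\gamma_0)-\int_0^{Ks}\partial_{\gamma_0}p(Y+s'\gamma_0)\,ds'.
\]
Apply Caccioppoli's inequality for \eqref{eq:p} in $B$, and \eqref{eq:poincare} in $B'$. This gives
\[
\fint_{\frac12B}|\nabla p|^2\le C_*\fint_{B'}|\nabla p|^2+C\fint_{\mathcal T}\big(|\nabla f|^2+|\nabla A|^2+\eps^2|\nabla p|^2\big),
\]
where $C_*$ does not depend on $K$ or on the later constants.

Multiply by $u(X)$ and integrate in $X$. Suppose that a given point $Z$ lies in the ball $B'$ associated with $X$. For small $\eps$, flatness gives $u(Z)=(1+Kf(Z))s+O(s)$ and $\gamma_0=\gamma(Z)+O(1/K)$. Hence $s\approx u(Z)/K$, and $X$ lies within $O(s)$ of the point $Z-Ku(Z)\gamma(Z)/(1+Kf(Z))$. The constants here are again independent of $K$. By Fubini's theorem,
\[
\int_{\cR_0}u|\nabla p|^2\le\Big(\frac{C_*'}K+C\eps^2\Big)\cQ+C\int u\chi^2|\nabla f|^2+C\cA,
\]
with $C_*'$ independent of $K$. Take $K$ large and $\eps$ small, and use \eqref{eq:layer}. Since $\cQ<\infty$, this proves \eqref{eq:coercive}.

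\textbf{Step 4: a logarithmic estimate.} By \eqref{eq:good}, on $\cR$ we have
\[
\eta\eps\le g:=\lambda+2\eta\eps-f\lesssim\eps.
\]
Define functions of $f$ by
\[
\phi=-\log\frac g{\eta\eps},\qquad\Psi=f\phi-2\int_\lambda^f\phi.
\]
Then $\phi\le0$, $\phi'=1/g$, $\phi''=1/g^2$ and $\Psi'=f\phi'-\phi$. Also $|\phi|\lesssim\log(1/\eta)$, and $\Psi=f\phi+O(1)$ for small $\eps$. Put
\[
\cI=\int u\chi^2\frac{|\nabla f|^2}{g^2}.
\]
By \eqref{eq:coercive}, $\cQ\lesssim\eps^2(\cI+r^{n+1})$.

Test \eqref{eq:p} with $u\chi^2\phi'\gamma_k$ and sum in $k$. We use $\phi'\gamma\cdot p_t=\partial_t\phi-\phi'A_tp\cdot\nu$, which is justified by mollification. The result is
\begin{equation}\label{eq:tested}
\begin{aligned}
0={}&\int u\chi^2\phi''\,\partial_\gamma F\cdot\nabla f-\int\phi\,u\,\partial_t\chi^2+\int\chi^2\big(\phi'\,\partial_\gamma F\cdot p-\phi\,u_t\big)\\
&+\int u\phi'\,\partial_\gamma F\cdot\nabla\chi^2+\sum_k\int u\chi^2\phi'\,\partial_kF\cdot\nabla\gamma_k-\int u\chi^2\phi'A_tp\cdot\nu.
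\end{aligned}
\end{equation}
By \eqref{eq:chain}, $\partial_\gamma F=A\nabla f+O(|\nabla A|)$.

The third integral in \eqref{eq:tested} has no factor $u$, and we must rewrite it. From $F=f\nu+T$ and $T\cdot p=0$ we get $\partial_\gamma F\cdot p=|p|\partial_\gamma f-T\cdot\partial_\gamma p$. Also $|p|\gamma=f\nu+T'$ with $T'\cdot p=0$. So \eqref{eq:chain} gives
\[
\partial_\gamma F\cdot p=f\partial_\nu f+(T'-T)\cdot\nabla f+(\partial_TA)p\cdot\nu.
\]
The last term differentiates $A$ only along the level sets of $u$; this is the reason for our choice of $f$. By \eqref{eq:tang}, $u_t=\partial_\nu f+\mathcal N$ with $\mathcal N$ tangential. Hence the third integral equals
\begin{equation}\label{eq:third}
-\int\Psi\,\partial_\nu\chi^2+\int\chi^2\Big((T'-T)\cdot\nabla\phi+\phi'(\partial_TA)p\cdot\nu-\phi\,\mathcal N-\Psi\dv\nu\Big).
\end{equation}

Apply Lemma~\ref{lem:null}(a) to each term in the last integral of \eqref{eq:third}, taking $G=\phi$ in the first and $G=A_{ij}$ in the second. Then \eqref{eq:tested} becomes
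\begin{equation}\label{eq:identity}
\int u\chi^2\frac{A\nabla f\cdot\nabla f}{g^2}-\int\big(\Psi\,\partial_\nu\chi^2+\phi\,u\,\partial_t\chi^2\big)=\mathcal E+\int u\chi^2\phi'A_tp\cdot\nu,
\end{equation}
where
\[
|\mathcal E|\lesssim\int u\chi\frac{|\nabla f|}g\Big(|\nabla\chi|+\chi\cD+\chi\frac{|\nabla A|}{\eta\eps}\Big)+\frac\cQ{\eta\eps}+\int u|\nabla\chi|\Big(\cD\log\frac1\eta+\frac{|\nabla A|}{\eta\eps}\Big).
\]
Use the Cauchy--Schwarz inequality, \eqref{eq:layer}, and $\cQ\lesssim\eps^2(\cI+r^{n+1})$. If $\eps$ is small in terms of $\eta$, and $\tau$ is small in terms of $\eps$, we obtain $|\mathcal E|\le\cI/(4C_A)+Cr^{n+1}$.

For the last term of \eqref{eq:identity}, use Lemma~\ref{lem:null}(b) with $G=A_{ij}$ and $w=\chi^2\phi'p_j\nu_i$. The field $wp/|p|^2$ is a Lipschitz function of $(\chi,p,A)$, with a constant depending on $\eta$ and $\eps$. By \eqref{eq:poincare}, \eqref{eq:p} and \eqref{eq:layer}, its oscillation $\cO$ is at most $C_{\eta,\eps}(\cQ+r^{n+1})$. So this term is at most $C_{\eta,\eps}\cA^{1/2}(\cQ+r^{n+1})^{1/2}$. For small $\tau$ this is at most $\cI/(4C_A)+Cr^{n+1}$.

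It remains to examine the second integral in \eqref{eq:identity}. Define the measure
\[
d\mathfrak m=1_\cR\,\zeta_1(u/r)^2\,(\zeta^2)'(u/d_\rho)\,d_\rho^{-1}\,dX.
\]
Its mass is at most $Cr^{n+1}$. Where $\zeta_1$ is differentiated we have $r\le u\le2r$, so $g\le4\eta\eps$ and $|\phi|+|\Psi|\lesssim1$. These terms contribute $O(r^{n+1})$. When $\zeta$ is differentiated we use
\[
\partial_\nu\frac u{d_\rho}=\frac{|p|+O(\kappa)}{d_\rho},\qquad u\,\partial_t\frac u{d_\rho}=\frac{uu_t+O(\kappa^2)}{d_\rho},
\]
which hold where $u\le2d_\rho$, with absolute constants in the $O$ terms. The term containing $u_t$ contributes at most $C\log(1/\eta)\int_\cL\cD\lesssim r^{n+1}$. As $\Psi=-f|\phi|+O(1)$ and $\kappa$ is small, we get
\[
-\int\big(\Psi\,\partial_\nu\chi^2+\phi\,u\,\partial_t\chi^2\big)\ge c\int|\phi|\,d\mathfrak m-Cr^{n+1}.
\]
Altogether,
\begin{equation}\label{eq:log}
\cI+\int\log\frac g{\eta\eps}\,d\mathfrak m\lesssim r^{n+1},\qquad\text{and hence}\qquad\cQ\lesssim\eps^2r^{n+1}.
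\end{equation}

\textbf{Step 5: losses and tilts are rare.} We have
\[
\int|\nu-e|^2\partial_\nu\chi^2=\int\chi^2\big(2e\cdot\partial_\nu\nu-|\nu-e|^2\dv\nu\big).
\]
The bracket is tangential, by \eqref{eq:tang}. By Lemma~\ref{lem:null}(a), the right side is at most $C\cQ+C\int_\cL\cD\lesssim\eps r^{n+1}$. Where $\zeta_1$ is differentiated, $|\nu-e|\lesssim\theta^2$. Hence
\begin{equation}\label{eq:tilt}
\int|\nu-e|^2\,d\mathfrak m\lesssim\eps r^{n+1}.
\end{equation}

Let $z\in\Delta$ be visible, with $s=s(z)\ge\rho$, and suppose that $X=X(s,z)$ is a loss or a tilt. Then $s<r/100$. On $B(X^+,s/\Lambda)$ we have $1/3\le u/d_\rho\le3/2$, so this ball has $\mathfrak m$-measure at least $cs^{n+1}$. On the same ball, $g\ge\eps/2$ if $X$ is a loss, by \eqref{eq:good}, and $|\nu-e|\ge1/8$ if $X$ is a tilt. For any family of such points $z_i$ whose balls $\Delta(z_i,2s(z_i)/\kappa)$ are disjoint, \eqref{eq:log} and \eqref{eq:tilt} therefore give
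\[
\sum_is(z_i)^{n+1}\lesssim\Big(\frac1{\log(1/2\eta)}+\eps\Big)r^{n+1}.
\]
Let $\rho\to0$, and choose $\eta$ and $\eps$ small. By Vitali's lemma, the balls in \eqref{eq:cover} that come from losses and tilts cover a set of measure at most $|\Delta|/4$. Those with $z\notin\Delta$ cover at most a quarter of $\Delta$, because $\kappa$ is small. So at least half of $\Delta$ is covered by $\{d=0\}$ and by the balls of visible exits and gains. These exits and gains belong to $\cV$. If $d(z)=0$, then $X(s,z)$ converges as $s\to0$ to a point of $\Sigma$ over $z$, by \eqref{eq:near}, and $D$ vanishes at that point. This proves (2).

\textbf{Step 6: the $\beta$-numbers.} Let $Q\in\cF$. Moving up a vertical line from a point that nearly realizes $\inf_QD$, we find $X_Q\in\cV$ with $u(X_Q)=\ell(Q)$ and $\dist(X_Q,Q)\lesssim\ell(Q)$. Put
\[
W_Q=W_m(X_Q),\qquad a_Q^2=\ell(Q)^{-n-1}\int_{W_Q}u\cD^2.
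\]
The sets $W_Q$ have bounded overlap. So \eqref{eq:log}, with $\rho\to0$, gives $\sum_\cF a_Q^2\sigma(Q)\lesssim r^{n+1}$.

Let $P_Q$ be the best $t$-independent affine approximation to $u$ in $L^2(W_Q)$. By flatness, $|\nabla P_Q|\approx1$ and $|P_Q|\lesssim\ell(Q)$ on $B_Q$. The set $W_Q$ is the product of a convex set and a time interval, and Poincar\'e's inequality gives $\fint_{W_Q}|u-P_Q|^2\lesssim\ell(Q)^2a_Q^2$. Suppose that $Q'\in\cF$ meets $B_Q$ and has size $\ell(Q)$ or $\ell(Q)/2$. By \eqref{eq:branch} and the choice of $m$, the set $W_Q\cap W_{Q'}$ contains a ball of radius comparable to $\ell(Q)$. Hence
\[
|P_Q-P_{Q'}|\lesssim\ell(Q)(a_Q+a_{Q'})\quad\text{on }B_Q.
\]

Let $Y\in\Sigma\cap B_Q$. The cubes of $\cF$ that contain $Y$ and have size at most $\ell(Q)$ occupy consecutive generations, starting at size $\ell(Q)$. If there are none, then $D(Y)\ge\ell(Q)$. If there is a smallest one, its size is at most $2D(Y)$. In every case, telescoping gives
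\[
|P_Q(Y)|\lesssim D(Y)+\ell(Q)a_Q+\sum_{\substack{Y\in Q'\in\cF\\ \ell(Q')\le\ell(Q)}}\ell(Q')a_{Q'}.
\]
Using the plane $\{P_Q=0\}$ and the Cauchy--Schwarz inequality,
\[
\beta(Q)^2\sigma(Q)\lesssim\int_{B_Q}\frac{D^2}{\ell(Q)^2}\,d\sigma+\sum_{\substack{Q'\in\cF,\ Q'\cap B_Q\ne\emptyset\\ \ell(Q')\le\ell(Q)}}\frac{\ell(Q')}{\ell(Q)}\,a_{Q'}^2\sigma(Q').
\]
Sum over $Q\in\cF$. Since $D\lesssim\ell(Q)$ on $B_Q$, the first terms form a geometric series at each point, and contribute at most $C\sigma(B(X_*,Cr))$. The second terms contribute at most $C\sum_\cF a_{Q'}^2\sigma(Q')$. This proves (1).
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:tree}}]
For $Y\in\Sigma$ and $s\ge0$, put
\[
J(Y,s)=\sum_{Y\in Q'\in\bT,\ \ell(Q')\le s}\beta(Q')^2.
\]
As $\beta\lesssim1$, we have $J(Y,s')\le J(Y,s)+C\log(2s'/s)$ for $s'\ge s>0$. Fix $Q\in\bT$. Let $\lambda^{(j)}=\lambda_0+j\eta\eps$, and let $j_*$ be the first index with $\lambda^{(j_*)}>\lambda_1$. We prove the following by downward induction on $j\le j_*$.

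\smallskip
\emph{There are constants $R_j,N_j,c_j'>0$, with $R_j$ independent of $\theta$ and $\tau$, such that the following holds. If $X$ is very flat, $f(X)\ge\lambda^{(j)}$ and $B(X,R_ju(X))\subset B(Z_Q,c_0\ell(Q))$, then}
\[
\sigma\big(\{Y\in B(X,R_ju(X)):\ J(Y,u(X))\le N_j\}\big)\ge c_j'\,u(X)^{n+1}.
\]

For $j=j_*$ there is no such $X$, and we take $R_{j_*}=1$. Assume the statement for $j+1$. Set
\[
R'=R_{j+1}+2^{H+1}+C/\kappa,\qquad R_j=16R'+C,
\]
with $C$ large. Let $X_*$ satisfy the hypotheses for $j$, and put $\lambda=\lambda^{(j+1)}$. We may assume that $f(X_*)<\lambda$, since otherwise the statement for $j+1$ applies. Let $r\in2^{\mathbb Z}$ satisfy $r\le u(X_*)<2r$. By \eqref{eq:near}, some cube of size $r$ lies within $2C_0r$ of $X_*$, and it is contained in $Q$. If it is not in $\bT$, then $J(\cdot,r)=0$ on it and we are done. Otherwise Proposition~\ref{prop:stage} applies.

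Let $X\in\cV$ be an exit or a gain, and let $s=u(X)$. There is a set $G_X\subset\Sigma\cap B(X,R's)$, with $\sigma(G_X)\ge c's^{n+1}$, on which $J(\cdot,\tau s)\le N_{j+1}$. For an exit this is the cube outside $\bT$. For a gain it is given by the inductive hypothesis. Here $c'$ and the constants below may depend on all the parameters. On $G_X$ we have $D\le(R'+1)s$. So $G_X$ is contained in
\[
G=\{Y\in\Sigma\cap B(X_*,R_jr):\ J(Y,D(Y))\le N'\},\qquad N'=N_{j+1}+C\log(R'/\tau).
\]
The set $G$ also contains $\{D=0\}$, and $\sigma(\{D=0\})\gtrsim|\pi(\{D=0\})|$ because $\pi$ is Lipschitz. Apply Vitali's lemma to the projections of the balls $B(X,R'u(X))$. The sets $G_X$ of the selected points are disjoint, so part (2) of Proposition~\ref{prop:stage} gives $\sigma(G)\ge c''r^{n+1}$.

For $Y\in G$ we have $J(Y,r)\le N'+\sum_{Q'\in\cF}\beta(Q')^21_{Q'}(Y)$. By part (1) and Chebyshev's inequality, this is bounded by a constant on half of $G$. The induction is complete.

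Now take the point $X$ given by Lemma~\ref{lem:first} for this value of $R_0$, and use the case $j=0$. We find that $J(\cdot,\ell(Q))\le N_0+C\log(2/\tau)$ on a subset of $Q$ of measure at least $c_0'(\tau\ell(Q))^{n+1}$. This holds for every $Q\in\bT$. Lemma~\ref{lem:pack}(b), applied in $\D(Q(\bT))$ to $b_Q=\beta(Q)^21_\bT(Q)$, finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:main2}}]
Fix $Q^0$. By Definition~\ref{def:corona} and Lemma~\ref{lem:regular}, $\D(Q^0)$ is a union of $\tau$-regular trees and single cubes. The measures of the top cubes and the single cubes have sum at most $C\sigma(Q^0)$. Apply Proposition~\ref{prop:tree} to the trees, and the bound $\beta\lesssim1$ to the single cubes.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:Ainfty}}]
Combine Theorems~\ref{th:corona} and \ref{th:main2}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:main}}]
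Theorems~\ref{th:corona} and \ref{th:main2} give (1)$\Rightarrow$(2)$\Rightarrow$(3). For (3)$\Rightarrow$(1) we quote two results.

The first is the bilateral corona decomposition of a p-UR set \cite[Theorem 3.3]{BHHLNc}. Given $\eta_1>0$, the grid $\D$ splits into trees and exceptional cubes, such that the top cubes and the exceptional cubes satisfy a Carleson packing condition. Each tree $\bS$ has a graph $\{x_0=\psi(z)\}$, in rotated spatial coordinates, with Lip(1,1/2) constant at most $\eta_1$ and with $D_t^{1/2}\psi$ uniformly bounded in parabolic BMO. For $Q\in\bS$, inside $B(Z_Q,\ell(Q)/\eta_1)$, the graph and $\Sigma$ lie within $\eta_1\ell(Q)$ of each other.

The second concerns the convolution $\psi_s$ of such a function with a smooth, even, parabolic approximate identity at scale $s$. By \cite{HL96},
\[
\big(s|\nabla_{s,x'}^2\psi_s|^2+s|\partial_t\psi_s|^2+s^3|\nabla_{s,x'}\partial_t\psi_s|^2\big)\,dz\,ds
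\]
is a Carleson measure.

Let $v$ be a solution with $|v|\le1$, extended by zero outside $\Omega$. Assign to each Whitney cube $I$ a nearby dyadic cube of comparable size. Caccioppoli's inequality gives $\int_{I^*}|\nabla v|^2\delta\lesssim\ell(I)^{n+1}$. This handles the exceptional cubes, and also the Whitney cubes of size at least $c\diam\Sigma$. So it suffices to bound the integral of $|\nabla v|^2\delta$ over the Whitney cubes assigned to $\bS$ by $C\sigma_\bS$, where $\sigma_\bS=\sigma(Q(\bS))$. Here $\bS$ is any subtree of one of the trees above.

Let $C_3$ be large and $\rho>0$. Let $\chi$ be the sum of $\varphi_I$ over the Whitney cubes with $\rho\le\ell(I)\le C_3\ell(Q(\bS))$ and $\inf_Id_\bS\le C_3\ell(I)$. If $\chi$ is not constant on $I^*$, then $\ell(I)$ is comparable to $\rho$, to $\ell(Q(\bS))$, or to the values of $d_\bS$ on the nearby part of $\Sigma$. By Lemma~\ref{lem:pack}(a), these cubes satisfy $\sum\ell(I)^{n+1}\lesssim\sigma_\bS$.

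Define $u>0$ on the two sides of the graph by $x_0=\pm u+\psi_u(z)$, and use the notation of Subsection~\ref{sub:ibp} for this $u$. Let $\cR$ be the union of the interiors of the cubes $I^*$ that meet the support of $\chi$. For small $\eta_1$ we have $u\approx\delta$ and $|p|\approx1$ on $\cR$. The quoted Carleson estimate and the DKP condition give
\[
\int_\cR u\big(\cD^2+u_t^2+u^2|p_t|^2+u^2|A_t|^2\big)\lesssim\sigma_\bS.
\]

Put $\mathcal J=\int u\chi^2|\nabla v|^2$. Test the identity $L(v^2)=-2A\nabla v\cdot\nabla v$ with $u\chi^2/f$. Writing $A^Tp/f=\nu+T''$, where $T''\cdot p=0$, we get
\[
c\mathcal J\le-\int\chi^2(\nu+T'')\cdot\nabla v^2-\int uA\nabla v^2\cdot\nabla\frac{\chi^2}f+\int v^2u\,\partial_t\frac{\chi^2}f+\int w\,u_t,\qquad w=\frac{v^2\chi^2}f.
\]
Each of the four terms is at most $C\sigma_\bS^{1/2}(\mathcal J+\sigma_\bS)^{1/2}$, for the following reasons. In the first, move $\partial_\nu$ off $v^2$, and apply Lemma~\ref{lem:null}(a) to $\chi^2v^2\dv\nu$ and to $\chi^2T''\cdot\nabla v^2$. The second is handled by the Cauchy--Schwarz inequality. In the third, the part with $\partial_t\chi^2$ is $O(\sigma_\bS)$. For the rest, use Lemma~\ref{lem:null}(b) with $G=1/f$, noting that $\cO(v^2\chi^2p/|p|^2)\lesssim\mathcal J+\sigma_\bS$ by \eqref{eq:poincare}. For the fourth, write
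\[
\int w\,u_t=-\int u\,u_t\dv\big(wp/|p|^2\big)-\int u\,w\,\partial_t\log|p|,
\]
and use the Cauchy--Schwarz inequality and Lemma~\ref{lem:null}(b) again. Thus $\mathcal J\lesssim\sigma_\bS$. Letting $\rho\to0$ proves (1).
\end{proof}

\begin{remark}[Dependencies of constants]
The constants $\lambda_0,\lambda_1,C_0$ are fixed in Section~\ref{sec:flat}. Next come $K$ and $m$ (Steps 2, 3 and 6 of Section~\ref{sec:stop}), then $M$, $C_2$ and $\kappa$, and then $\Lambda=\Lambda(M)$ from Proposition~\ref{prop:persist}. We fix $\eta$ in Step 5, where the implicit constants involve only the preceding ones. Proposition~\ref{prop:persist} then gives $H$, and we choose $\eps$. This determines $j_*$ and the radii $R_j$. Finally we choose $\theta$, and then $\tau$. All of these constants are structural.
\end{remark}

The DKP condition has been used here in its gradient form. We have not treated the weaker form in which only the oscillations of $A$ on Whitney cubes are controlled.

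\end{document}
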